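\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Capa}{\mathrm{Cap}}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sH}{\mathcal H}
\newcommand{\sV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Adjunction for K\"ahler-Einstein metrics]{Adjunction for K\"ahler-Einstein Metrics and Their Volume Forms at the Boundary}
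\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to an error tending to zero, the potential of the K\"ahler-Einstein metric of an arbitrary canonically polarized log canonical pair along every log canonical stratum. The variables always separate. The potential is asymptotic to the sum of the twisted K\"ahler-Einstein potential of the log canonical centre and an explicit multiple of the logarithm of a concave homogeneous function on the boundary cone. It follows that K\"ahler-Einstein metrics obey adjunction: the boundary value of the metric is the canonical metric of the centre. This extends the volume form formula and the self-similarity found by Yau and Zhang on Siegel varieties to all such pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout this paper, $(X,\Delta)$ is a complex projective log canonical (lc) pair of dimension $n$ such that the $\Q$-Cartier divisor $L=K_X+\Delta$ is ample.

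Yau and Zhang \cite{YZ} record the expectation that the K\"ahler-Einstein metric of a quasi-projective manifold should govern its good compactifications. They test it on Siegel varieties and find two things. First, in a toroidal chart the volume form is a constant multiple of
$$\frac{dV}{\prod_i|w_i|^2\;F(\log|w_1|,\dots,\log|w_n|)^{g+1}},$$
where $F$ is a homogeneous polynomial and $-\log F$ solves a real Monge-Amp\`ere equation. Second, the K\"ahler form has a limit along each boundary divisor, and this limit comes from lower genus. Both facts are read off from the explicit Bergman metric.

We show that both facts hold asymptotically for every pair $(X,\Delta)$, although in general there is no group and no model metric. By Berman and Guenancia \cite{BG}, the pair has a unique K\"ahler-Einstein current of full mass,
\begin{equation}\label{KE}
\omega=\theta+dd^c\varphi,\qquad \omega^n=e^{\varphi}\mu .
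\end{equation}
Here $\theta$ is the curvature of a Fubini-Study metric on $L$ and $\mu$ is the volume form defined by that metric. Let $\pi:Y\to X$ be a resolution with $K_Y+B=\pi^*L$, where $B$ has simple normal crossing support. Let $S=\{w_1=\dots=w_d=0\}$ be a stratum of the components of $B$ of coefficient one, and let $Z=\pi(S)$ be the corresponding lc centre. Put
\begin{gather*}
m=\dim Z,\qquad c=n-m,\qquad \kappa=c+k,\\
k=\text{the largest codimension of such a stratum with image }Z .
\end{gather*}
The strata of codimension $k$ over $Z$ are log Calabi-Yau fibrations. Taking the residue of $\mu$ and integrating along their fibres gives a measure $\mu_Z$ on $Z$. This is the analytic form of Kawamata's subadjunction \cite{Kaw,Kol}. It defines a canonical current on the normalization of $Z$:
\begin{equation}\label{TKE}
\omega_Z=\theta+dd^c\varphi_Z,\qquad \omega_Z^m=e^{\varphi_Z}\mu_Z .
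\end{equation}
This is a twisted K\"ahler-Einstein current in the sense of Song and Tian \cite{ST}. On a Zariski open set, \eqref{TKE} says that $\mathrm{Ric}\,\omega_Z=-\omega_Z+\omega_{WP}$, where $\omega_{WP}$ is the Weil-Petersson form of the fibration.

Our main result (Theorem \ref{main}) is the volume form formula
\begin{equation}\label{intro1}
\omega^n=\frac{e^{\varphi_Z+o(1)}\;\mu}{h_S(-\log|w_1|^2,\dots,-\log|w_d|^2)^{\,\kappa}}\qquad(w\to0).
\end{equation}
The function $h_S$ is positive, concave and homogeneous of degree one, and it does not depend on the point of $S$. It comes from a Minkowski problem in the local ring $\sO_{X,Z}$, which takes the place of the real Monge-Amp\`ere equation of \cite{YZ}. The error tends to zero in $L^1$ along every direction of the open cone, and pointwise at very general points and directions. As a consequence (Theorem \ref{adjunction}), along every component $\{w=0\}$ of $B$ of coefficient one,
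\begin{equation}\label{intro2}
\lim_{t\to0}\ \omega|_{\{w=t\}}=\pi^*\omega_Z
\end{equation}
as currents. A similar statement holds at the corners. Nothing is assumed about the singularities of $X$, the dual complex, or the other centres that meet $Z$. We do not obtain smooth convergence or curvature estimates.

Asymptotics of this precision have been known where a model metric is at hand. For smooth $X$ and a normal crossing boundary, the metric was constructed in \cite{Kob,TY}. Its boundary behaviour is described by Schumacher \cite{Sch}, Rochon and Zhang \cite{RZ}, and Guenancia and Wu \cite{GW}. Wu \cite{Wu} allows certain degenerations of the log canonical bundle along the boundary. Surface singularities and cones over abelian varieties are treated by Datar, Fu and Song \cite{DFS} and by Fu, Hein and Jiang \cite{FHJ}, and cones over Calabi-Yau manifolds by Chen and Sha \cite{CS}. For general pairs there are estimates of $\varphi$ by iterated logarithms \cite{DGG,DFS,Tang}, and Fu and Song \cite{FS} identify the metric completion with the klt locus. These general results do not give the limit of the potential or of the metric.

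The proof compares $\varphi$ with potentials built from ideals. Section 2 constructs $\varphi_Z$. Section 3 studies rescaled limits of plurisubharmonic functions and shows that they do not jump between strata. Section 4 produces ideals whose Monge-Amp\`ere measures approximate the required measure on the boundary cones. The approximation is only weak. This suffices because, in both directions, the comparison principle needs only an \emph{upper} bound for $\varphi$ on the support of the model measure. The comparison is carried out in Section 5.

Several tools are borrowed. The variational argument of Section 4 is a local version of that of Boucksom, Favre and Jonsson \cite{BFJ1,BFJ2}. Lemmas \ref{measure} and \ref{model} are analogues of results of \cite{BJ} and \cite{Fav} on degenerating families. The idea of comparing complex and non-Archimedean potentials by a uniform version of Ko\l odziej's estimate \cite{Kolo} is due to Y.~Li \cite{Li}, for degenerations of Calabi-Yau manifolds.

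\medskip
\noindent{\bf Notation.}
We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$ and $\theta_\chi=\theta+dd^c\chi$, and we usually omit pull-backs. A \textbf{model} is a projective birational morphism $\pi:Y\to X$ with $Y$ smooth, $K_Y+B=\pi^*L$, and $B=\sum B_iE_i$ of simple normal crossing support. Locally on $Y$, the measure $\mu$ is $\prod|w_i|^{-2B_i}$ times a smooth positive volume form. An \textbf{lc stratum} is a connected component of an intersection of divisors with $B_i=1$.

Near a stratum we use coordinates $(y,w)$, where the $w_i$ define the divisors containing it. We often write
$$w=e^{-Tx/2+\sqrt{-1}\vartheta},\qquad x\in\R^d_{>0},\quad T\to\infty,$$
and $d\vartheta$ is the Haar probability measure. Narrow convergence of measures is convergence against bounded continuous functions. Finally, $G(t)=\min\{\max\{t,0\},1\}$, so that $1-G(t)=G(1-t)$.

\section{Log canonical centres and their twisted K\"ahler-Einstein metrics}

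\subsection{Facts from pluripotential theory}
We work on resolutions, where $\theta$ is semi-positive and big. Let $\MA(u)$ be the non-pluripolar Monge-Amp\`ere measure of a $\theta$-psh function $u$. It is local in the plurifine topology. Let $\sE$ be the class of functions of full mass. We use the following facts (cf. \cite{BEGZ,EGZ,GZ}).

\smallskip
\noindent(P1) If $u\in\sE$ and $v$ is $\theta$-psh, then $\int_{\{u<v\}}\MA(v)\le\int_{\{u<v\}}\MA(u)$. Applying this to $v-t$ and integrating over $0\le t\le1$ gives
\begin{equation}\label{comp}
\int G(v-u)\,\MA(v)\le\int G(v-u)\,\MA(u).
\end{equation}
It also follows that $v\le u$ if $\MA(u)\le e^u\nu$ and $\MA(v)\ge e^v\nu$ for a measure $\nu$ with almost everywhere positive density.

\smallskip
\noindent(P2) If $\nu\neq0$ has density in $L^p$ for some $p>1$, then the equations $\MA(u)=e^u\nu$ and $\MA(u)=\mathrm{const}\cdot\nu$ have bounded solutions.

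\smallskip
\noindent(P3) Suppose that uniformly bounded $\theta$-psh functions $\chi_a$ and uniformly bounded quasi-continuous functions $f_a$ converge in capacity to functions $\chi$ and $f$ of the same kinds. Then $\int f_a\MA(\chi_a)\to\int f\,\MA(\chi)$.

\subsection{Residue measures}
We fix an lc centre $Z$, with $m,c,k,\kappa$ as in the introduction. A \textbf{top stratum} is an lc stratum of codimension $k$ with image $Z$. Its residue measure $\mu_S$ is defined by
$$\mu=(1+o(1))\,\mu_S\otimes\prod_i d(-\log|w_i|^2)\,d\vartheta_i\qquad(w\to0).$$
Suppose that a function $f$ on $S$ is constant on the connected components of the fibres of $S\to Z$. For general $z\in Z$, let $\overline f(z)$ be the arithmetic mean of its values on the components over $z$.

\begin{proposition}[Koll\'ar \cite{Kol}]\label{kollar}
The number $k$ does not depend on the model, and:
\begin{enumerate}
\item every lc stratum whose image contains $Z$ contains a top stratum;
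\item the measure $\mu_Z=\pi_*\mu_S$ depends neither on the model nor on the top stratum $S$, and $\int f\,d\mu_S=\int\overline f\,d\mu_Z$ for $f\geq0$ as above.
\end{enumerate}
\end{proposition}

\begin{proof}
On a dlt model, (1) and the independence of $S$ are Theorem 10 and Proposition 14 of \cite{Kol}. By Theorem 1(5) there, the crepant birational self-maps of $S$ over $Z$ permute the components of a general fibre transitively. Such a map multiplies $\mu_S$ by a constant, since it induces an automorphism of the pull-back of a multiple of $L$. Pushing forward to $Z$ shows that the constant is $1$. This gives the last formula.

On any model, and on any dlt model, the valuations of log discrepancy zero are the monomial valuations along lc strata. Consider those whose centre contains $Z$. Statement (1) says that the ones with centre $Z$ and rational rank $k$ are dense among them, and this does not involve the model. At a valuation of this last kind, the local equations on two models differ by units and a unimodular monomial substitution. Such a substitution identifies the two strata birationally and preserves the residue measure.
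\end{proof}

Until Section 5.4 we fix a model $Y$ and a simple normal crossing divisor $E=\sum_{i\in J}E_i$ containing the exceptional locus and the support of $B$. After blowing up, we may assume that every non-empty $E_I=\bigcap_{i\in I}E_i$ is connected. We may also assume that the ideals of $Z$ and of the non-klt locus pull back to ideals of divisors supported on $E$.

Let $\ell_i\geq0$ be minus the logarithm of the squared norm of the canonical section of $\sO(E_i)$, and let $\ell=(\ell_i)_{i\in J}$. Write $\mathcal I_Z\sO_Y=\sO(-\sum\rho_iE_i)$ and $\rho(x)=\sum\rho_ix_i$. We also fix two $\theta$-psh functions $\psi,\psi'\le0$ on $X$.
\begin{itemize}
\item $\psi=\frac1N\log\|f_0\|^2$. Here $f_0\in H^0(X,NL)$ vanishes on $\mathrm{Sing}\,Z$ and on all lc centres not containing $Z$, but not on $Z$.
\item $\psi'$ is formed in the same way from generators of the ideal of the non-klt locus. Thus $\psi'=-\rho'(\ell)+O(1)$ for a linear form $\rho'$ with non-negative coefficients, which are positive when $B_i=1$.
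\end{itemize}

For a top stratum $S=E_I$, let $\sigma_S=\R^I_{>0}\subset\R^J$. Let $\Sigma$ be the union of these cones and $\lambda$ its Lebesgue measure. On $\bigsqcup_SS\times\sigma_S$ we put the measure $\Lambda=\sum_S\mu_S\otimes\lambda$.

\subsection{The metric of a centre}
For $\ep>0$ the measure $e^{\ep\psi}\mu_S$ has density in some $L^p$ with $p>1$, because $f_0$ vanishes on all lc strata properly contained in $S$. The same then holds for $e^{\ep\psi}\mu_Z$ on a resolution of $Z$. Indeed, a small negative power of the Jacobian of a surjective morphism of projective manifolds is integrable. So H\"older's inequality bounds the measure of a Borel set by a positive power of its volume.

Fix a volume form $dV$ on the resolution and put $\mu_R=\min\{\mu_Z,R\,dV\}$ for $R\geq1$. Let $\varphi_R$ be the bounded solution of $\MA(\varphi_R)=e^{\varphi_R}\mu_R$.

\begin{lemma}\label{centre}
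As $R\to\infty$, the $\varphi_R$ decrease to the unique solution $\varphi_Z\in\sE$ of \eqref{TKE}. For $0<\ep<1$ we have $\varphi_Z\ge\ep\psi-C_\ep$.

For each $R$ there are smooth strictly $\theta$-psh functions $\chi_a$ on $X$, bounded above independently of $a$ and $R$, with the following properties on $Z$. They are bounded uniformly in $a$, they converge to $\varphi_R$ in capacity, and
\begin{equation}\label{chi}
\chi_a\ge\varphi_Z+(\psi-C_R)/a .
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be a bounded solution of $\MA(u)=\mathrm{const}\cdot e^{\ep\psi}\mu_Z$. For large $C$, the function $v=(1-\ep)u+\ep\psi-C$ satisfies $\MA(v)\ge e^v\mu_Z$. By (P1), the $\varphi_R$ decrease and stay above $v$. Their limit solves the equation on $\{f_0\ne0\}$. Its mass is at least that of $\ep\psi$ by \cite[Theorem 1.16]{BEGZ}, hence at least $(1-\ep)^m\int_Z\theta^m$. So it lies in $\sE$. Uniqueness follows from (P1).

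The function $\max\{(1-\frac1a)\varphi_R+\frac1a\psi,\ \inf\varphi_R-1\}$ is constant near $\mathrm{Sing}\,Z$, so it is $\theta$-psh on $Z$. By \cite[Theorem B]{CGZ}, it extends to a $\theta$-psh function on the ambient projective space whose maximum is larger by at most $1$. The extension is a decreasing limit of smooth $\theta$-psh functions. For $\chi_a$ we take a late term of this sequence, multiplied by a constant slightly less than $1$.
\end{proof}

\subsection{Rescaled volume forms}
For fixed $\ep>0$, put
$$\mu^T=T^{-k}e^{\ep\psi+\ep\psi'/T}\mu .$$

\begin{lemma}\label{measure}
Consider a chart of $Y$ in which the divisors with $B_i=1$ are indexed by $I_0$. There, $\mu^T$ is bounded by a sum of measures
\begin{equation}\label{major}
T^{-k}f_I(y)\,dy\prod_{i\in I}e^{-\ep'\ell_i/T}d\ell_i\,d\vartheta_i .
\end{equation}
The sum is over the $I\subset I_0$, possibly empty, with $\pi(E_I)\supset Z$. The variable $y$ stands for the coordinates other than $w_i$, $i\in I$. We have $\ep'>0$ and $f_I\in L^p$ for some $p>1$.

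Let $f_j$ be uniformly bounded functions on $Y$ and let $T_j\to\infty$. Suppose that $f_j(y,e^{-T_jx/2+\sqrt{-1}\vartheta})\to f(y,x)$ locally in measure along every top stratum. Then
$$\int f_j\,d\mu^{T_j}\longrightarrow\int f\,e^{\ep\psi-\ep\rho'}d\Lambda .$$
\end{lemma}

\begin{proof}
At a point of the chart, order the $|w_i|$, $i\in I_0$, increasingly. Let $I$ be the longest initial segment with $\pi(E_I)\supset Z$. If there is a next index $e$, then $f_0$ vanishes on $E_I\cap E_e$. Hence $\|f_0\|\le C|w_e|\le C\prod_{i\in I_0\setminus I}|w_i|^{1/n}$. This gives \eqref{major} on the region belonging to $I$.

By Proposition \ref{kollar}(1), either $E_I$ is a top stratum or $|I|<k$. In the second case \eqref{major} has mass $O(1/T)$. In the first case we use dominated convergence in the variables $(y,x,\vartheta)$.
\end{proof}

\section{Limits of plurisubharmonic functions along boundary strata}

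\subsection{Limit functions}
We call $I$ \textbf{vertical} if $\emptyset\ne E_I\subset\pi^{-1}(Z)$. In that case $\rho_i>0$ for some $i\in I$.

\begin{definition}
Let $T_j\to\infty$. A sequence of $\theta$-psh functions $u_j$ is \textbf{admissible} if, for each $\delta>0$, it is uniformly bounded above on the sets $\{\rho(\ell)\ge\delta T_j\}$. For vertical $I$, its \textbf{limit function} on $E_I\times\R^I_{>0}$ is
$$\Phi_I(y,x)=\sup\Big\{\limsup_j u_j(p_j)\ \Big|\ p_j\to y,\ \ \ell_i(p_j)/T_j\to x_i\ \ (i\in I)\Big\}.$$
For top strata we write $\Phi_S$, or simply $\Phi$.
\end{definition}

The function $\Phi_I$ is upper semicontinuous. If $I\subset I'$, then $\Phi_{I'}(y,x)\le\Phi_I(y,x_I)$, where $x_I$ is the projection of $x$ to $\R^I$.

\begin{lemma}\label{limit}
After passing to a subsequence, the functions $\Phi_I$ do not change along further subsequences, and each of them is either identically $-\infty$ or has the following properties.
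\begin{enumerate}
\item $\Phi_I(y,\mathrm{Re}\,\zeta)$ is $\theta$-psh in $(y,\zeta)$. It is convex and non-increasing in $x$, and constant on the connected components of the fibres of $\pi|_{E_I}$.
\item If $x_j\to x\in\R^I_{>0}$, then $u_j(y,e^{-T_jx_j/2+\sqrt{-1}\vartheta})\to\Phi_I(y,x)$ in $L^1_{loc}(dy\,d\vartheta)$.
\end{enumerate}
The same holds for strata over $Z$ on any other model. If all $u_j\le0$, it holds for non-vertical $I$ too.
\end{lemma}

\begin{proof}
Let $q$ be a potential of $\theta$ in a chart, and put
$$U_j(y,x)=\max\{(u_j+q)(y,w)\ |\ |w_i|^2\le e^{-T_jx_i}\}.$$
The maximum is attained on the distinguished torus. The functions $U_j(y,\mathrm{Re}\,\zeta)$ are psh, non-increasing in $x$, and locally uniformly bounded above. So a subsequence tends to $-\infty$ locally uniformly or converges in $L^1_{loc}$. By Hartogs' lemma the limit is $\Phi_I+q(y,0)$. Since $E_I$ is connected, the same alternative holds in all charts. The fibres of $\pi$ are compact and $\theta$ vanishes on them. This proves (1).

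For (2), the definition of $\Phi_I$ bounds the upper limit pointwise. It therefore suffices to bound the lower limit of the integrals from below. We may assume $u_j+q\le0$ on the region concerned. If $x'_i>x_i$ for all $i$, the Poisson inequality on the polydisc gives
$$\int(u_j+q)(y,e^{-T_jx_j/2+\sqrt{-1}\vartheta})\,d\vartheta\ge(1+o(1))\,U_j(y,x').$$
Integrate in $y$ and average over $x'$ in a small box. Let $j\to\infty$, and then let the box shrink to $x$.
\end{proof}

We always pass to such a subsequence.

\subsection{Passing from one stratum to another}
A convex function may jump at the boundary of its domain. The compactness of the fibres of $\pi$ prevents this for limit functions.

\begin{lemma}\label{nojump}
Let $I$ be vertical, let $e\notin I$ and $I'=I\cup\{e\}$, and suppose that $\pi(E_{I'})=\pi(E_I)=W$. Let $W^\circ\subset W$ be a smooth dense open set over which $E_I$ and $E_{I'}$ are smooth. Let $N$ be a connected component of the fibre of $E_I$ over a point $z_0\in W^\circ$. Then, for $x_0\in\R^I_{>0}$,
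$$\Phi_I(N,x_0)=\limsup_{y\to N\cap E_e,\ x\to x_0,\ \tau\to0}\Phi_{I'}(y,x,\tau).$$
\end{lemma}

\begin{proof}
The inequality $\ge$ is clear. For the converse we may assume $\Phi_I(N,x_0)>-\infty$.

The stratum $E_{I'}$ surjects onto the Stein factorization of $E_I\to W$. Hence $N\cap E_e$ is a non-zero effective divisor on the compact K\"ahler manifold $N$. By solving a Laplace equation on $N$, we can choose the metric of $\sO(E_e)$ so that its curvature $\gamma$ has positive trace on $N$. This changes $\ell_e$ by a bounded function, and $dd^c\ell_e=\gamma$ off $E_e$.

Let $q=|z-z_0|^2$ in a local embedding of $X$. Choose a small neighbourhood $\mathcal N$ of $N$ in $Y$ with $q>0$ on $\partial\mathcal N\cap E_I$. At each point of $E_I$ near $\overline{\mathcal N}$ there is then a unit vector $\xi$, tangent to the fibre, with $\gamma(\xi,\overline\xi)\ge c_0>0$. Fix $0<r<\min_i x_{0,i}$. For large $A$ put $\tau=A^{-2}$, and consider
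$$Q_j=A\big(q+|\ell_I/T_j-x_0|^2\big)-C_1A\,\ell_e/T_j$$
on the compact set
$$\Omega_j=\overline{\mathcal N}\cap\{|\ell_I/T_j-x_0|\le r,\ \ell_e\le\tau T_j\}.$$

At a point $(y,w)\in\Omega_j$, take the vector $\xi$ with the same coordinates as the one chosen at $(y,0)$. Then $d\pi(\xi)=O(|w|)$ is exponentially small in $T_j$, and $\partial\ell_i(\xi)=O(1)$ for $i\in I$. Therefore
$$(\theta+dd^cQ_j)(\xi,\overline\xi)\le A\,(C-C_1c_0+o(1))/T_j .$$
This is negative if $C_1$ is large, independently of $A$. So $u_j-Q_j$ is strictly subharmonic on a small disc through each interior point of $\Omega_j$ where it is finite. Its maximum is thus attained on $\partial\Omega_j$.

By approaching a point of $N\setminus E_e$, we see that this maximum is at least $\Phi_I(N,x_0)-o(1)$ along a subsequence. On $\partial\mathcal N$ and on $\{|\ell_I/T_j-x_0|=r\}$ we have $u_j-Q_j\le C-A/C$. So for large $A$ the maximum lies on $\{\ell_e=\tau T_j\}$. In the limit we obtain a point $(y,x)$ with $y\in E_{I'}\cap\overline{\mathcal N}$ and
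$$\Phi_I(N,x_0)\le\Phi_{I'}(y,x,\tau)-A\big(q(y)+|x-x_0|^2\big)+C_1/A .$$
Here $\Phi_{I'}$ is bounded above independently of $A$. Hence $y\to N$ and $x\to x_0$ as $A\to\infty$, and the lemma follows.
\end{proof}

\begin{corollary}\label{dichotomy}
Either $\Phi_S\not\equiv-\infty$ for every top stratum $S$, or $u_j\to-\infty$ uniformly on $\{\rho(\ell)\ge\delta T_j\}$ for every $\delta>0$.
\end{corollary}

\begin{proof}
Call a vertical $I$ finite if $\Phi_I\not\equiv-\infty$. If the second alternative fails, then some vertical divisor is finite. Choose one whose image $W$ is maximal, and a general point $z\in W$. Every stratum meeting $\pi^{-1}(z)$ has image containing $W$.

Let $E_i$ be a finite vertical divisor meeting $\pi^{-1}(z)$. By maximality, $\pi(E_i)=W$. If a vertical divisor $E_e$ meets $E_i$ over $z$, then $\{i,e\}$ is finite by Lemma \ref{nojump}. Hence $\{e\}$ is finite. The fibre $\pi^{-1}(z)$ is connected and is covered by vertical divisors, so all vertical divisors meeting it are finite. Each top stratum lies in one of them. Adding its indices one at a time and using Lemma \ref{nojump}, we see that it is finite.
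\end{proof}

\begin{corollary}\label{moment}
Let $T$ be large and let $u\le0$ be $\theta$-psh with $\sup_{\{\rho(\ell)\ge T\}}u\ge-1$. Then $\int|u|^{2n}d\mu^T\le C_\ep$.
\end{corollary}

\begin{proof}
Take $I$ and a chart as in \eqref{major}, with local potential $q$. Let $M(t)$ be the supremum of $u+q$ over the set where $y$ lies in a fixed ball and $|w_i|^2\le e^{-t}$ for $i\in I$.

We claim that $M(T)\ge-C$. For empty $I$ this is the usual compactness of $\theta$-psh functions. Otherwise, a sequence of counterexamples would have $\Phi_I\equiv-\infty$. Then $\Phi_S\equiv-\infty$ for a top stratum $S\subset E_I$, contrary to Corollary \ref{dichotomy}.

The function $M$ is convex, non-increasing and bounded above, so $M(t)\ge-C(1+t/T)$. Now let $t=(t_i)\in\mathbb N^I$, and rescale the polydisc of radii $e^{-t_i/2}$ to unit size. The local $L^p$ estimate for psh functions bounds every $L^p$ norm of $u$ on $\{t_i\le\ell_i\le t_i+1\}$, for the measure $dy\,d\ell\,d\vartheta$, by $C_p(1+|t|/T)$. Apply H\"older's inequality in \eqref{major} and sum over $t$, using $|I|\le k$.
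\end{proof}

\section{A Minkowski problem on the boundary cones and model potentials}

\subsection{Ideals as functions on valuations}
Let $(\sO,\fm)$ be the local ring of $X$ at the generic point of $Z$. It is normal of dimension $c$. Let $\sV$ be the compact space of semivaluations $v:\sO\to[0,\infty]$ with $v(\fm)=1$. Functions on $\sV$ are extended homogeneously of degree one to multiples of its elements.

Let $\sH$ be the set of functions $g(v)=v(\fa)/l$, with $\fa$ an $\fm$-primary ideal and $l\geq1$ an integer. It is stable under sums and minima, contains the positive rational constants, and separates points. By the Stone-Weierstrass theorem, $\sH-\sH$ is dense in $C^0(\sV)$.

On a normal blow-up on which $\fa$ is invertible, put $D_g=\sum g(\ord_\Gamma)\Gamma$, where $\Gamma$ runs over the prime divisors with centre $Z$. Let $d_\Gamma\geq0$ be the degree of $(-D_g)^{c-1}$ on the generic fibre of $\Gamma\to Z$. We define a measure $M_g$ on $\sV$ and a number $e(g)$ by
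$$\int f\,dM_g=\sum_\Gamma d_\Gamma f(\ord_\Gamma),\qquad e(g)=\int g\,dM_g=e(\fa)/l^c .$$
Here $e(\fa)$ is the Hilbert-Samuel multiplicity. The function $e$ is non-decreasing on $\sH$. In particular $e(g)\ge(\min g)^c$.

The map $r(v)=(v(E_i))_{i\in J}\in\R^J$ is defined and continuous on the open set of those $v$ that are finite on the ideal of $\pi(E)$. A point $x\in\sigma_S$, where $S=E_I$, defines a monomial valuation $v_x$ with $r(v_x)=x$ and $v_x(\fm)=\rho(x)$. We identify $x$ with $v_x$. Each $g\in\sH$ is concave and non-decreasing on $\sigma_S$, and
\begin{equation}\label{retract}
g(v)\ge g(r(v)_I)\qquad\text{if }r(v)_I\in\sigma_S .
\end{equation}
Izumi's theorem \cite{Rees} says that a divisorial valuation centred at $\fm$ is bounded by a multiple of $\ord_\fm$. Applied to $v_{(1,\dots,1)}$, it gives
\begin{equation}\label{izumi}
g(x)\le C|x|\min_\sV g\qquad(g\in\sH,\ x\in\Sigma).
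\end{equation}

\begin{lemma}\label{variation}
Let $g\in\sH$ with $C^{-1}\le g\le C$, and let $f=f_1-f_2$ with $f_1,f_2\in\sH$. For small rational $t>0$ there is $g'\in\sH$ with $g'\ge g+tf$ and
$$e(g')\le e(g)+ct\int f\,dM_g+C't^2 .$$
The constant $C'$ and the range of $t$ depend only on $C,f_1,f_2$.
\end{lemma}

\begin{proof}
Realize $\sO$ as the local ring of a closed point on a normal projective variety over a field of characteristic zero. We divide all intersection numbers and dimensions by the degree of this point. Let $C_1\ge 2C+\max f_1+\max f_2$ be an integer. Choose an ample divisor $A$ such that, for all $l$, the sections of $lA$ surject onto $\sO/\fm^{C_1l}$ and $\fm^{C_1l}(lA)$ is globally generated.

On a common blow-up, the divisors $A-D_g$, $A-D_{f_1}$ and $A-D_{f_2}$ are then nef. Their mixed intersection numbers lie in $[0,A^c]$. For nef classes, Siu's inequality \cite[Theorem 2.2.15]{Laz} states that $\mathrm{vol}(A_1-A_2)\ge A_1^c-cA_1^{c-1}A_2$. We apply it to
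$$A_1=A-D_g+t(A-D_{f_1}),\qquad A_2=t(A-D_{f_2}).$$
With $D=D_g+tD_{f_1}-tD_{f_2}$, it gives
$$\mathrm{vol}(A-D)\ge A^c-e(g)-ct\int f\,dM_g-C't^2 .$$

For divisible $l$, let $\mathfrak b_l\subset\sO$ be the ideal of functions whose divisor is at least $lD$. It is $\fm$-primary and contains $\fm^{C_1l}$. Hence
$$A^c-\mathrm{vol}(A-D)=\lim_l\frac{c!\,\mathrm{length}(\sO/\mathfrak b_l)}{l^c}=\lim_l\frac{e(\mathfrak b_l)}{l^c}.$$
The last equality holds for all graded families of $\fm$-primary ideals in $\sO$, by \cite{Cut}. Take $g'(v)=v(\mathfrak b_l)/l$ with $l$ large.
\end{proof}

\subsection{The Minkowski problem}
Let $\Sigma_R=\{x\in\Sigma:|x|\le R\rho(x)\}$, with $R$ so large that this set has interior points. Write $\lambda|_{\Sigma_R}=\rho^{k-1}d\rho\,d\nu_R$ in polar coordinates. Thus $\nu_R$ is a finite measure on $\Sigma\cap\sV$. Put $C_0=c\binom nm\kappa^c$.

\begin{proposition}\label{minkowski}
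There is a sequence $g_b\in\sH$ with $C_R^{-1}\le g_b\le C_R$ that converges locally uniformly on $\Sigma$ to a function $h_R$, and such that
$$(\mathrm{id},g_b)_*\big(C_0M_{g_b}\big)\longrightarrow(\mathrm{id},h_R)_*\big(h_R^{-k-1}\nu_R\big)$$
weakly on $\sV\times\R$.
\end{proposition}

\begin{proof}
Let $g_b$ be a minimizing sequence for the functional
$$\mathcal J(g)=\frac{C_0}{c}\,e(g)+\frac1k\int g^{-k}d\nu_R .$$
The first term bounds $\min g_b$ from above. The second term and \eqref{izumi} bound it from below. By \eqref{izumi} again, $g_b\le C_R$ on $\Sigma_R\cap\sV$ for some integer $C_R$. We replace $g_b$ by $\min\{g_b,C_R\}$, which does not increase $\mathcal J$. By concavity, a subsequence converges locally uniformly on $\Sigma$.

For $f\in\sH-\sH$, Lemma \ref{variation} gives
$$\inf\mathcal J\le\mathcal J(g_b)+t\int f\,\big(C_0\,dM_{g_b}-g_b^{-k-1}d\nu_R\big)+Ct^2 .$$
Let $b\to\infty$ and then $t\to0$, for both $f$ and $-f$. We obtain $C_0M_{g_b}\to h_R^{-k-1}\nu_R$. Comparing $g_b$ with its multiples gives in the same way
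\begin{equation}\label{energy}
C_0\int g_b\,dM_{g_b}\longrightarrow\int h_R^{-k}d\nu_R .
\end{equation}
So any weak limit of the measures in the statement has first marginal $h_R^{-k-1}\nu_R$. By \eqref{retract} and the continuity of $r$, it is carried by $\{(v,t):t\ge h_R(v)\}$. By \eqref{energy}, the integral of $t-h_R(v)$ vanishes. Hence it is carried by the graph of $h_R$.
\end{proof}

\subsection{Model potentials}
Let $g=v(\fa)/l\in\sH$ be bounded by an integer $C$. We may assume $\fa\supset\fm^{Cl}$. Extend $\fa$ to the $Z$-primary ideal sheaf on $X$. Choose sections $f_\alpha$ of a multiple of $L$ that generate it, and normalize them so that
$$H=-\frac1l\log\sum_\alpha\|f_\alpha\|^2\ge0 .$$
Then $H\le C\rho(\ell)+O(1)$. Take a resolution $Y'\to Y$ on which the ideal is invertible and all divisors involved have normal crossings. For some $N>0$, the form $\beta=N\theta-dd^cH$ extends smoothly to $Y'$ and is semi-positive.

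Consider an lc stratum with image $Z$ on any model. Let $x_0$ have $\Q$-linearly independent coordinates. If $y_0$ lies outside a proper closed subset, which does not depend on $x_0$, then
\begin{equation}\label{tropical}
T^{-1}H(y,e^{-Tx/2+\sqrt{-1}\vartheta})\to g(v_{x_0})\qquad\text{as }(y,x,T)\to(y_0,x_0,\infty).
\end{equation}
Indeed, the expansion of each $f_\alpha$ in $w$ has a unique monomial of least $x_0$-weight. This monomial is a vertex of the Newton polyhedron. We only have to exclude the zeros of the coefficients at the vertices.

Let $\chi$ be smooth and strictly $\theta$-psh, and let $F$ be smooth, convex and decreasing on $[0,\infty)$. Then $\Psi=\chi+F(H/T)$ is $\theta$-psh for large $T$. If $F(t)\geq-C\log(2+t)$, then $\Psi$ has at most log-log singularities, so $\Psi\in\sE$ (cf. \cite{GZ}).

\begin{lemma}\label{model}
Let $\delta>0$. Restrict $T^c\MA(\Psi)$ to $\{H>\delta T\}$, and take its image under $p\mapsto(p,\ell(p)/T,H(p)/T)$. As $T\to\infty$, this measure converges narrowly to
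$$c\binom nm\sum_\Gamma\int_\delta^\infty|F'(t)|^{c-1}F''(t)\;\big(\theta_\chi^m\wedge\beta^{c-1}\big)\big|_\Gamma\otimes\delta_{(t\,x_\Gamma,\,t)}\,dt .$$
Here $\Gamma$ runs over the prime divisors of $Y'$ with centre $Z$, and $x_\Gamma=r(\ord_\Gamma)/g(\ord_\Gamma)$.
\end{lemma}

\begin{proof}
Put $\Omega=\theta_\chi+T^{-1}|F'|(\beta-N\theta)$, a bounded form on $Y'$. Then
$$\MA(\Psi)=\Omega^n+nT^{-2}F''\,dH\wedge d^cH\wedge\Omega^{n-1}.$$
The volume of $\{H>s\}$ in $Y'$ decays exponentially in $s$, so the first term is negligible.

Let $\Theta$ be a monomial of degree $n-1$ in $\theta_\chi,\theta,\beta$. The positive measure $dH\wedge d^cH\wedge\Theta$ disintegrates as $\int\nu_s\,ds$, with $\nu_s$ supported on $\{H=s\}$. Let $\sum a_\Gamma\Gamma$ be the polar divisor of $H$. For smooth $f$, the Stokes and Poincar\'e-Lelong formulas give
$$\int f\,d\nu_s=\sum a_\Gamma\int_\Gamma f\,\Theta+O(e^{-s/C}).$$
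The error is the integral over $\{H>s\}$ of a form with $L^{3/2}$ coefficients.

Every polar divisor maps into $Z$. So the monomials of degree greater than $m$ in $\theta_\chi,\theta$ contribute exponentially small terms. In the variable $t=s/T$, those of degree less than $m$ in $\theta_\chi$ contribute $O(T^{-c-1})$. There remains $\theta_\chi^m\wedge\beta^{c-1}$, with the coefficient $n\binom{n-1}m=c\binom nm$. It vanishes on $\Gamma$ unless $\Gamma$ dominates $Z$, and then $a_\Gamma=g(\ord_\Gamma)$. \emph{In the statement, the restriction to $\Gamma$ is counted with this multiplicity $g(\ord_\Gamma)$.}

The limit gives no mass to the crossings. Near any other point of $\Gamma$ we have $\ell/H\to x_\Gamma$. We conclude by dominated convergence in $t$.
\end{proof}

Now fix $R$, a real number $s$, and $\delta>\max\{0,-s\}$. Take $F$ as above with $F(t)=-\kappa\log(t+s)$ for $t\ge\delta$; if $s>0$, we use this formula for all $t\geq0$. Let $H_b$ belong to the function $g_b$ of Proposition \ref{minkowski}, and let $\chi_a$ be as in Lemma \ref{centre}. For $0\le\ep<\frac12$ and $\eta\in\R$, put
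\begin{align*}
\Psi&=\chi_a+F(H_b/T),&\Psi'&=(1-2\ep)\Psi+\ep\psi+\ep\psi'/T-\eta,\\
P&=\varphi_R+F(h_R),&P'&=(1-2\ep)P+\ep\psi-\ep\rho'-\eta .
\end{align*}
The first line lives on $X$ and the second on $\bigsqcup S\times\sigma_S$. Put $\Lambda_R=\mathbf 1_{\Sigma_R}\frac{d\mu_R}{d\mu_Z}\Lambda\le\Lambda$. In what follows, limits are taken first as $T=T_j\to\infty$, then as $b\to\infty$, and then as $a\to\infty$.

\begin{proposition}\label{test}
For every admissible sequence $u_j$,
\begin{multline*}
\limsup\ T_j^c\int_{\{H_b>\delta T_j\}}G(u_j-\Psi')\,\MA(\Psi)\\
\le\int_{\{h_R>\delta\}}G(\Phi-P')\,e^P\Big(1+\frac s{h_R}\Big)^{k-1}d\Lambda_R .
\end{multline*}
With $G(\Psi'-u_j)$ and $G(P'-\Phi)$ in the two integrals, the lower limit of the left side is at least the right side.
\end{proposition}

\begin{proof}
For a top stratum $S=E_I$, let $N_S$ be the set of $x\in\R^J_{\ge0}$ whose coordinates in $I$ are positive and larger than all the others. These sets are disjoint open neighbourhoods of the cones $\sigma_S$. For $x\in N_S$ and $t\ge\delta$, consider the function
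$$f_{x,t}=G\big(\Phi_S(\cdot,x_I)-(1-2\ep)(\chi_a+F(t))-\ep\psi+\ep\rho'(x)+\eta\big)$$
on $S$, set equal to $1$ where $\psi=-\infty$. Define $\gamma(x,t)=\int_Z\overline{f_{x,t}}\,\theta_\chi^m$ with $\chi=\chi_a$. Outside the sets $N_S$, define $\gamma=\int_Z\theta^m$. By Fatou's lemma, $\gamma$ is upper semicontinuous.

By the definition of $\Phi_S$, the number $f_{x,t}(y)$ bounds the upper limit of $G(u_j-\Psi')$ along points converging to $(y,x,t)$ in the sense of Lemma \ref{model}. If $x_\Gamma\in N_S$, then $\Gamma$ maps into $S$ and dominates the Stein factorization of $S\to Z$. The degree of $\beta^{c-1}$ on the fibres over this factorization is constant. Therefore
$$\int_\Gamma f_{x,t}\,\theta_\chi^m\wedge\beta^{c-1}=d_\Gamma\,\gamma(x,t).$$
We have $|F'|^{c-1}F''=\kappa^c(t+s)^{-c-1}$. So by Lemma \ref{model}, with its multiplicities $g_b(\ord_\Gamma)$, the upper limit in $j$ is at most
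$$C_0\int_\sV g_b(v)\int_\delta^\infty\gamma\Big(\frac{t\,r(v)}{g_b(v)},t\Big)\frac{dt}{(t+s)^{c+1}}\,dM_{g_b}(v).$$

In the coordinates $x=tv/h_R(v)$ we have $\lambda|_{\Sigma_R}=t^{k-1}dt\;h_R^{-k}d\nu_R$. By Proposition \ref{minkowski} and upper semicontinuity, the upper limit in $b$ is at most
$$\int_{\Sigma_R\cap\{h_R>\delta\}}\gamma(x,h_R(x))\,(h_R+s)^{-c-1}h_R^{1-k}\,d\lambda .$$
The weight is integrable and equals $e^{F(h_R)}(1+s/h_R)^{k-1}$. Finally let $a\to\infty$. We use (P3), the equation $\MA(\varphi_R)=e^{\varphi_R}\mu_R$, and Proposition \ref{kollar}(2). This proves the first statement.

If $G$ is replaced by $1$, each step is a limit with equality. The second statement follows by subtraction, since $G(\Psi'-u_j)=1-G(u_j-\Psi'+1)$.
\end{proof}

\section{Asymptotic behaviour of K\"ahler-Einstein volume forms}

\subsection{The upper bound}

\begin{lemma}\label{upper}
If $u_j$ is admissible and $T_j^\kappa\MA(u_j)\ge e^{u_j}\mu$, then
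$$\Phi\le\varphi_R-\kappa\log h_R$$
for all large $R$.
\end{lemma}

\begin{proof}
Fix $s<0$. Since $H_b\le C_R\rho(\ell)+O(1)$, we have $u_j-\chi_a\le C$ on $\{H_b\ge|s|T_j\}$ for large $j$, with $C$ independent of $a$ and $b$. Choose $\delta\in(|s|,2|s|)$ with $-\kappa\log(\delta+s)>C+1$. Then $u_j<\Psi$ near $\{H_b=\delta T_j\}$. So the function equal to $\max\{u_j,\Psi\}$ on $\{H_b>\delta T_j\}$ and to $\Psi$ elsewhere is $\theta$-psh. Comparing it with $\Psi\in\sE$ by \eqref{comp}, we get
$$\int_{\{H_b>\delta T_j\}}G(u_j-\Psi)\,e^{u_j}T_j^{-k}\mu\ \le\ T_j^c\int_{\{H_b>\delta T_j\}}G(u_j-\Psi)\,\MA(\Psi).$$
On the left we use Lemma \ref{limit}(2), \eqref{tropical} and Fatou's lemma. On the right we use Proposition \ref{test} with $\ep=\eta=0$. As $s<0$ and $k\geq1$, the result is
$$\int_{\{h_R>\delta\}}G(\Phi-P)\,e^\Phi d\Lambda\le\int_{\{h_R>\delta\}}G(\Phi-P)\,e^Pd\Lambda_R<\infty .$$
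Since $\Lambda_R\le\Lambda$, it follows that $\Phi\le P$ almost everywhere on $\{h_R>\delta\}$. Let $s\to0$. An inequality between $\theta$-psh functions that holds almost everywhere holds everywhere.
\end{proof}

\begin{corollary}\label{admissible}
For any $T_j\to\infty$, the sequence $\varphi+\kappa\log T_j$ is admissible.
\end{corollary}

\begin{proof}
Let $M(t)=\sup_{\{\rho(\ell)\ge t\}}\varphi$. We must show that $M(t)+\kappa\log t$ is bounded above. Otherwise there are $T_j\to\infty$ at which this function tends to $\infty$ and is within $1$ of its supremum on $[1,T_j]$.

Then $u_j=\varphi-M(T_j)$ is admissible, since $u_j\le1-\kappa\log\delta$ on $\{\rho(\ell)\ge\delta T_j\}$ for $1/T_j\le\delta\le1$. By \eqref{KE}, for every constant $A$ the functions $u_j+A$ satisfy the hypothesis of Lemma \ref{upper} for large $j$. Hence $\Phi\equiv-\infty$. But the supremum of $u_j$ on $\{\rho(\ell)\ge T_j\}$ is $0$. This contradicts Corollary \ref{dichotomy}.
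\end{proof}

\subsection{Separation of variables}
From now on we put $u_T=\varphi+\kappa\log T$ and $u_j=u_{T_j}$. Thus
$$T^c\MA(u_T)=e^{u_T}T^{-k}\mu .$$

\begin{proposition}\label{separation}
There is a positive continuous function $h$ on $\overline\Sigma\cap\{\rho>0\}$, homogeneous of degree one and independent of the sequence $T_j$, such that
$$\Phi_I(y,x)=\varphi_Z(\pi(y))-\kappa\log h(x)$$
for every lc stratum $E_I$ with image $Z$. On $\Sigma$ it is the locally uniform limit of $h_R$ along a sequence $R\to\infty$.
\end{proposition}

\begin{proof}
Let $0<s\le1$ and $0<\ep<\frac12$. The function $\Psi'$ is $\theta$-psh, and $\MA(\Psi')\ge(1-2\ep)^n\MA(\Psi)$. By \eqref{comp},
$$(1-2\ep)^n\,T_j^c\int G(\Psi'-u_j)\,\MA(\Psi)\le\int G(\Psi'-u_j)\,e^{u_j}T_j^{-k}\mu .$$
The integrand on the right is at most $e^{\Psi'}$, and $e^{\Psi'}T^{-k}\mu\le C\mu^T$ with $C$ independent of $T,b,a,R$. So Lemma \ref{measure} and dominated convergence apply on the right. On the left we use Proposition \ref{test} and let $\delta\to0$. As $s>0$, we obtain
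\begin{equation}\label{lower}
(1-2\ep)^n\int G(P'-\Phi)\,e^Pd\Lambda_R\le\int G(P'-\Phi)\,e^\Phi d\Lambda .
\end{equation}

If all $\Phi_S$ were $-\infty$, the left side would be positive and the right side zero. So by Corollary \ref{dichotomy}, no $\Phi_S$ is identically $-\infty$. Lemma \ref{upper} now shows that the concave functions $h_R$ are locally bounded on $\Sigma$ as $R\to\infty$. We fix, once and for all, a sequence of $R$ along which they converge locally uniformly to a function $h\ge0$. On each cone, $h$ is concave, homogeneous and non-decreasing. In particular $h\le C|x|$.

By Fatou's lemma on the left and dominated convergence on the right, \eqref{lower} remains true with $\Lambda$ in place of $\Lambda_R$ and with $P=\varphi_Z-\kappa\log(h+s)$. Its right side is finite. For this $P$, Lemma \ref{centre} gives
$$P'-P=\ep(\psi-2\varphi_Z)+\ep\big(2\kappa\log(h+s)-\rho'\big)-\eta\le C_2\ep-\eta ,$$
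with $C_2$ independent of $\ep$ and $s$. Choose
\begin{equation}\label{eta}
\eta=C_2\ep-n\log(1-2\ep).
\end{equation}
Then $e^\Phi<(1-2\ep)^ne^P$ on $\{\Phi<P'\}$, so this set is null by \eqref{lower}. Letting $\ep\to0$ and $s\to0$, we get $\Phi\ge\varphi_Z-\kappa\log h$ almost everywhere. In particular $h>0$. Lemma \ref{upper} gives the reverse inequality. Both sides are $\theta$-psh in $(y,\zeta)$, so they agree everywhere.

Extend $h$ to $\overline{\sigma_S}$ as the decreasing limit of $h(x+\tau(1,\dots,1))$ as $\tau\to0$. The extension is concave and upper semicontinuous on a polyhedral cone, hence continuous. Let $E_I\supset S$ have image $Z$. By Lemma \ref{nojump} and descending induction on $I$, the formula holds for $E_I$ over a dense open subset of $Z$. Hence it holds everywhere. Since $\Phi_I<\infty$, the extension is positive on this face. The formula also shows that its value there does not depend on $S$. By Proposition \ref{kollar}(1), this covers all lc strata with image $Z$.
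\end{proof}

\subsection{A uniform lower bound}
Let $\Capa(K)$ be the supremum of $\int_K\MA(u)$ over the $\theta$-psh functions $u$ with $-1\le u\le0$.

\begin{lemma}\label{capacity}
For large $T$ and every Borel set $K$,
$$\mu^T(K)\le C_\ep\big(T^c\,\Capa(K)\big)^2 .$$
\end{lemma}

\begin{proof}
We may assume that $K$ is compact and non-pluripolar. As $\mu^T$ has bounded mass, we may also assume that $T^c\Capa(K)$ is small. For $M\ge1$, let $v$ be the regularized supremum of the $\theta$-psh functions that are $\le0$ on $Y$ and $\le-M$ on $K$. Then $-M\le v\le0$, and $v=-M$ almost everywhere on $K$. Moreover $\MA(v)=0$ on $\{v<0\}\setminus K$. Hence $\int_{\{v<0\}}\MA(v)\le M^n\Capa(K)$.

Let $\Psi_0=e^{-H/T}-1$, where $H=\rho(\ell)+O(1)$ belongs to the ideal $\fm$. By Lemma \ref{model}, the mass of $\MA(\Psi_0)$ on $\{\rho(\ell)\ge T\}$ is at least $c_1T^{-c}$, with $c_1>0$. If $v<-1$ on this set, then (P1) gives
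$$c_1T^{-c}\le\int_{\{v<\Psi_0\}}\MA(v)\le M^n\Capa(K).$$
Choose $M$ with $M^nT^c\Capa(K)=c_1/2$. Then $v\geq-1$ somewhere on $\{\rho(\ell)\ge T\}$. Corollary \ref{moment} gives $\mu^T(K)\le C_\ep M^{-2n}$.
\end{proof}

\begin{proposition}\label{uniform}
Let $s=\ep\in(0,\frac12)$ and let $\eta$ be given by \eqref{eta}. If $R$, $a$, $b$ are chosen large enough, in this order, then $u_T\ge\Psi'-2\ep$ on $X$ for all large $T$.
\end{proposition}

\begin{proof}
Put $U_\tau=\{u_T<\Psi'-\tau\}$ for $\tau\ge0$. The function $\Psi'$ is $(1-\ep/2)\theta$-psh for large $T$. Let $0<t\le\ep/2$, and let $u$ be $\theta$-psh with $-1\le u\le0$. Then $v=\Psi'-\tau+tu$ is $\theta$-psh, and $U_{\tau+t}\subset\{u_T<v\}\subset U_\tau$. By (P1),
$$t^n\,\Capa(U_{\tau+t})\le\int_{U_\tau}\MA(u_T)\le C\,T^{-c}\mu^T(U_\tau).$$
With Lemma \ref{capacity} this gives $\mu^T(U_{\tau+t})\le Ct^{-2n}\mu^T(U_\tau)^2$, where $C$ depends only on $\ep$. We iterate with $t=\ep/2,\ep/4,\dots$. It follows that $\mu^T(U_{2\ep})=0$ as soon as $\mu^T(U_\ep)$ is below a constant depending only on $\ep$.

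Now $\ep\,\mu^T(U_\ep)\le\int G(\Psi'-u_T)\,d\mu^T$. By Lemma \ref{measure}, the iterated limit of the right side in $T,b,a,R$ is $\int G(P'-\Phi)e^{\ep\psi-\ep\rho'}d\Lambda$. This is zero, by the proof of Proposition \ref{separation}. So the asserted inequality holds almost everywhere, and hence everywhere.
\end{proof}

\subsection{The volume form formula and adjunction}

\begin{theorem}\label{main}
Let $(X,\Delta)$ be a projective lc pair with $K_X+\Delta$ ample, and let $\omega^n=e^\varphi\mu$ be its K\"ahler-Einstein volume form. Let $S$ be an lc stratum of codimension $d$ on any model. Let $Z$ be its image, $\kappa=\mathrm{codim}\,Z+k$, and $\varphi_Z$ the twisted K\"ahler-Einstein potential of $Z$.

There is a positive concave function $h_S$ on $\R^d_{>0}$, homogeneous of degree one, such that in every chart along $S$,
$$\varphi\big(y,e^{-Tx/2+\sqrt{-1}\vartheta}\big)+\kappa\log h_S(Tx)\longrightarrow\varphi_Z(\pi(y))\qquad(T\to\infty)$$
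in the following two senses.
\begin{enumerate}
\item The convergence holds in $L^1_{loc}(dy\,d\vartheta)$, locally uniformly in $x\in\R^d_{>0}$.
\item There is a countable union of proper subvarieties of $S$ with this property. If $y_0$ lies outside it and $x_0$ has $\Q$-linearly independent coordinates, then the left side tends to $\varphi_Z(\pi(y_0))$ as $(y,x,T)\to(y_0,x_0,\infty)$, uniformly in $\vartheta$.
\end{enumerate}
For $d=1$ the condition on $x_0$ is empty.
\end{theorem}

\begin{proof}
The monomial valuation $v_x$ along $S$ has log discrepancy zero and centre $Z$. So on our fixed model it is the monomial valuation of the point $r(v_x)\in\overline\Sigma\cap\{\rho>0\}$. Put $h_S(x)=h(r(v_x))$. This is a continuous function of $x$.

(1) Let $T_j\to\infty$, and let $\Phi$ be the limit function of $u_j$ along $S$ for a subsequence. For rational $x$, the valuation $v_x$ is a multiple $t\,\ord_\Gamma$ of a divisorial valuation, and $\Gamma$ is obtained by blowing up strata. In suitable monomial coordinates $(w',w'')\in\C\times(\C^*)^{d-1}$ we have $\Gamma=\{w'=0\}$. The torus $\{|w_i|^2=e^{-Tx_i}\}$ becomes $\{|w'|^2=e^{-Tt},\ |w''_i|=1\}$.

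The limit function of $\Gamma$ does not depend on $w''$, by Lemma \ref{limit}(1). It is at most $\Phi(y,x)$ by definition. It is at least $\Phi(y,x)$, because $\Phi$ is the limit of the maxima over these tori. So the two functions are equal. At general points of $\Gamma$, its limit function does not depend on the model. Applying the same argument on our fixed model and using Proposition \ref{separation}, we get
$$\Phi(y,x)=\varphi_Z(\pi(y))-\kappa\log h_S(x).$$
This holds first for rational $x$ and general $y$. It extends to all $y$ by plurisubharmonicity, and to all $x$ by convexity. The limit does not depend on the subsequence, so Lemma \ref{limit}(2) proves (1). The function $h_S$ is log-concave and homogeneous of degree one, hence concave.

(2) The upper limit is at most $\varphi_Z(\pi(y_0))$, by the definition of $\Phi$. For the lower limit, take a sequence $\ep\to0$, and for each term choose $R,a,b$ as in Proposition \ref{uniform}. Call the resulting functions $\chi_\ep$, $g_\ep$, $H_\ep$. We can arrange that $a\ge(1+C_R)/\ep$, with $C_R$ as in \eqref{chi}, and that $g_\ep\to h$ locally uniformly on $\Sigma$. Since $g_\ep$ is non-decreasing on each closed cone, we have $\limsup_\ep g_\ep(v_{x_0})\le h_S(x_0)$.

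Exclude from $S$ the zeros of $f_0$, and the exceptional sets of \eqref{tropical} for the countably many $H_\ep$. Exclude also the corresponding set for $\psi'$, so that $\psi'/T$ stays bounded. At any remaining point $y_0$, Proposition \ref{uniform} gives
$$\liminf u_T\ge(1-2\ep)\Big(\chi_\ep(\pi(y_0))-\kappa\log\big(g_\ep(v_{x_0})+\ep\big)\Big)-C\ep ,$$
where $C$ depends on $y_0$ and $x_0$. Let $\ep\to0$ and use \eqref{chi}.
\end{proof}

\begin{theorem}\label{adjunction}
Let $(X,\Delta)$ be a projective lc pair with $K_X+\Delta$ ample, and let $\omega$ be its K\"ahler-Einstein current. Let $S=\{w=0\}$ be an lc stratum of codimension $d$ on any model, with image $Z$. In every chart along $S$, the following limits hold in the sense of currents.
\begin{enumerate}
\item If $d=1$, then $\omega|_{\{w=t\}}\to\pi^*\omega_Z$ as $t\to0$.
\item For every $x\in\R^d_{>0}$, the mean over $\vartheta$ of the restrictions of $\omega$ to $\{w=e^{-Tx/2+\sqrt{-1}\vartheta}\}$ tends to $\pi^*\omega_Z$ as $T\to\infty$. If the coordinates of $x$ are linearly independent over $\Q$, the mean is not needed.
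\end{enumerate}
\end{theorem}

\begin{proof}
The statement on means follows by applying $dd^c$ in $y$ to Theorem \ref{main}(1). In the other cases, the restrictions of $u_T$ to the slices are quasi-psh with a uniform lower bound on $dd^c$. They are locally uniformly bounded above by Corollary \ref{admissible}, and they converge almost everywhere by Theorem \ref{main}(2). Hence they converge in $L^1_{loc}$.
\end{proof}

\begin{remark}
Let $D$ be a simple normal crossing divisor on a projective manifold $\overline M$, with $K_{\overline M}+D$ big and semi-ample. Then $\overline M$ is a model of its log canonical model, and the two theorems apply to every stratum of $D$. Along a component of $D$, the rank of the boundary value of $\omega$ is $\dim Z$. The rate of growth of the volume form then gives $k$, and the Ricci curvature of the boundary value gives $\omega_{WP}$. So the metric on $\overline M\setminus D$ determines the dimension of the centre, the dimension of the dual complex over it, and the Weil-Petersson form of the Calabi-Yau fibration at infinity.
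\end{remark}

\begin{example}
Let $X$ be smooth and $\Delta=Z$ a smooth divisor. Then $c=k=1$, the space $\sV$ is a point, and Proposition \ref{minkowski} gives $h(x)^{-2}=2n\,x^{-2}$. The volume form is asymptotic to $2n\,e^{\varphi_Z}\mu/(\log|w|^2)^2$, and $\omega_Z$ is the K\"ahler-Einstein metric of $Z$. This agrees with \cite{Sch}.
\end{example}

\begin{example}
Let $X$ be the Satake compactification of a Siegel variety of genus $g\geq2$ with neat level. A smooth projective toroidal compactification with simple normal crossing boundary is a model, and $\omega$ is the Bergman metric (cf. \cite{Mum}). If $Z$ is the closure of a cusp of genus $g-r$, then
$$k=\frac{r(r+1)}2,\qquad c=r(g-r)+k,\qquad\kappa=r(g+1).$$
Let $\zeta_1,\dots,\zeta_d$ be the symmetric $r\times r$ matrices that generate the cone of $S$. Then $h_S$ is a constant multiple of $\det(\sum x_i\zeta_i)^{1/r}$. For $r=g$, formula \eqref{intro1} becomes the volume form formula of \cite{YZ}, and for general $r$, formula \eqref{intro2} is the restriction to lower genus found there.
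\end{example}

\end{document}
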